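# The vortex filament conjecture for hollow vortices

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hollow vortex is a cavity of constant pressure around which an ideal fluid circulates. We prove that every smooth, closed, embedded solution of the binormal flow, on any compact time interval, is the zero-thickness limit of smooth hollow vortex solutions of the three-dimensional Euler equations. No symmetry, analyticity, surface tension or viscosity is assumed. We also justify the nonlocal Rosenhead–Moore law for the centreline. The main step is the construction of an almost conserved action for the waves on the core.

## 1. Introduction

Let $\Omega(t)\subset\mathbb R^3$ be the exterior of a moving solid torus with boundary $\Sigma(t)$. The hollow vortex problem is

$$
\begin{cases}
u_t+u\cdot\nabla u+\nabla P=0,\quad \operatorname{div}u=0,\quad\operatorname{curl}u=0&\text{in }\Omega(t),\\
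P=0,\quad \text{normal velocity of }\Sigma(t)=u\cdot n&\text{on }\Sigma(t),\\
u\to0,\quad P\to 1/(2\varepsilon^2)&\text{at infinity},
\end{cases}\tag{1.1}
$$

with circulation $2\pi$ around the tube. With this normalization a straight hollow vortex has radius $\varepsilon$. Put

$$L=\log(1/\varepsilon),\qquad \tau=Lt/2,\qquad \mathbb T=\mathbb R/2\pi\mathbb Z .$$

The vortex filament conjecture, which goes back to Da Rios [3], predicts that thin vortex tubes move in the limit $\varepsilon\to0$ by the binormal flow

$$\gamma_\tau=\gamma_s\times\gamma_{ss},\qquad|\gamma_s|=1.\tag{1.2}$$

### Previous results

Chen, Walsh and Wheeler desingularized non-degenerate steady [1] and self-similarly collapsing [2] planar point vortex configurations into hollow vortices. In three dimensions, Hicks [11] formally computed the speed of a steady hollow ring, and Meyer and Seis [15] gave the first rigorous construction of such rings.

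For Euler flows in the whole space, the conjecture is known in symmetric settings, such as rings [8, 10] and helices [5]. Jerrard and Seis [12] proved it for general curves under the assumption that the vorticity stays suitably concentrated. The general case is open [4]. For Navier–Stokes there are short-time results for general curves at small Reynolds number [7]. For the Gross–Pitaevskii equation, del Pino, Juneman, Musso and Wei [6] recently constructed solutions following any smooth closed embedded binormal flow. To my knowledge there is no corresponding result for the Euler equations, with any kind of core.

### Results

For a closed curve $\gamma$, define the Biot–Savart field and Rosenhead's regularized velocity [17] by

$$u_\gamma(x)=\frac12\int_{\mathbb T}\frac{\gamma_s(s')\times(x-\gamma(s'))}{|x-\gamma(s')|^3}ds',\qquad 
W_r[\gamma](s)=\frac12\int_{\mathbb T}\frac{\gamma_s(s')\times(\gamma(s)-\gamma(s'))}{(|\gamma(s)-\gamma(s')|^2+r^2)^{3/2}}ds'.$$

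Throughout, $\mu=e^{-1/2}\varepsilon$.

**Theorem 1.** *Let $\gamma^0:[0,T]\times\mathbb T\to\mathbb R^3$ be a smooth solution of (1.2) such that every $\gamma^0(\tau,\cdot)$ is embedded. For all sufficiently small $\varepsilon$, problem (1.1) has a smooth solution on $0\le t\le 2T/L$ with free surface*

$$\Sigma(t)=\{\gamma^\varepsilon(\tau,s)+\varepsilon(1+h^\varepsilon(\tau,s,\theta))\,e_r:\ (s,\theta)\in\mathbb T^2\},$$

*where $e_r$ is the unit normal vector to $\gamma^\varepsilon$ at angle $\theta$. As $\varepsilon\to0$:*

*(a) $\gamma^\varepsilon\to\gamma^0$ in $C^\infty([0,T]\times\mathbb T)$, and $\sup_\tau\|\gamma^\varepsilon-\gamma^0\|_{C^1(\mathbb T)}\le C/L$.*

*(b) $h^\varepsilon=O(\varepsilon^2L^2)$ in every $C^k([0,T]\times\mathbb T^2)$.*

*(c) The normal part of $\partial_t\gamma^\varepsilon-W_\mu[\gamma^\varepsilon]$ is $O(\varepsilon L^{3/2})$ in every $C^k([0,T]\times\mathbb T)$.*

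*(d) Uniformly in time, $\|u-u_{\gamma^\varepsilon}\|_{L^2(\Omega(t))}\le C\varepsilon$, and for every test field $\zeta$,*

$$\Big|\langle\operatorname{curl}(1_{\Omega(t)}u),\zeta\rangle-2\pi\int_{\mathbb T}\gamma^0_s\cdot\zeta(\gamma^0)\,ds\Big|\le \frac CL\|\zeta\|_{C^1}.$$

The curve may have any knot type, and $T$ need not be small. Part (c) is the law of motion used by Moore [16]. For a circle of radius $R$ it gives Hicks's speed $\frac1{2R}(\log\frac{8R}\varepsilon-\frac12)$.

The conclusion holds for an open set of initial data. We describe nearby surfaces by graphs $h$ over the same curve $\gamma^\varepsilon$. The pair $(h,h_\tau)$ at $\tau=0$ then determines the initial domain and velocity.

**Theorem 2.** *For every $k$ there is $N$ such that the following holds for small $\varepsilon$. All smooth initial data $(h,h_\tau)$ within $\varepsilon^N$ of those of $h^\varepsilon$ in $C^N(\mathbb T^2)$ give rise to a smooth solution of (1.1) on $0\le t\le2T/L$ with $\|h-h^\varepsilon\|_{C^k}\le\varepsilon^k$.*

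These theorems concern hollow cores and well-prepared data. They do not settle the conjecture for smooth vorticity in $\mathbb R^3$.

### Idea of the proof

The core turns about $1/(\varepsilon^2L)$ times during the motion. In the fast time $\hat t=t/\varepsilon^2$, curvature is a perturbation of size $\varepsilon$. Standard energy estimates therefore allow errors to grow like $\exp(C/(\varepsilon L))$. For cores of uniform vorticity, growth at this rate is indeed predicted by the curvature instability of Fukumoto and Hattori [9].

Hollow cores narrowly avoid this instability. Kelvin's waves [13] on a straight hollow core have frequencies $m\pm\Lambda_m$, where $m$ is the angular mode and $\Lambda_m\ge|m|^{1/2}$ depends on the axial wavenumber. Curvature couples $m$ to $m\pm1$, so an unstable resonance requires $\Lambda_m+\Lambda_{m+1}=1$. On a closed tube $\Lambda_0\gtrsim L^{-1/2}$, and the resonance is missed by a logarithmic margin.

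Sections 6 and 7 turn this observation into a growth rate $C\varepsilon^2L^2$, hence a total loss of only $\varepsilon^{-C}$. Sections 2–5 construct an approximate solution whose error is smaller than every power of $\varepsilon$. Section 8 corrects it by Nash–Moser iteration. Pairing a high-order approximation with a polynomial loss is also the overall strategy of [6]. Here the problem is quasilinear and the stability mechanism is different.

## 2. Notation and the Biot–Savart field

A bar denotes the mean in $\theta$, and "mode" means Fourier mode in $\theta$. Constants are independent of $\varepsilon$.

For functions of $(\tau,s,\theta)\in[0,T]\times\mathbb T^2$, let $\|g\|_k$ be the $C^k$ norm. Let $|g|_k$ be the sum of the sup norms of $\partial_\tau^i\partial_{s,\theta}^\alpha g$ over $2i+|\alpha|\le k$. We write $g=O(a)$ if $|g|_k\le C_ka$ for all $k$. While the data ($\gamma$ or $f$, and $\eta$) are not yet fixed, $C_k$ may be an increasing function of their norms $|\cdot|_{k+d_0}$. Here $d_0$ is an absolute constant, independent of $k$.

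Call a smooth family $\gamma$ *admissible* if $|\gamma_s|=\lambda(\tau)$ is independent of $s$ and $\sup_\tau\|\gamma-\gamma^0\|_{C^2}$ is at most a small fixed constant. Admissible curves satisfy a uniform chord-arc condition.

Fix a smooth oriented normal frame along $\gamma^0$. Projection and orthonormalization give a normal frame $e_1,e_2$ along $\gamma$. Set

$$\mathbf t=\gamma_s/\lambda,\quad K=\gamma_{ss}/\lambda^2,\quad B=\mathbf t\times K,\quad e_r=\cos\theta\,e_1+\sin\theta\,e_2,\quad e_\theta=\mathbf t\times e_r,$$

$$\kappa=K\cdot e_r=B\cdot e_\theta,\qquad \varpi=\partial_se_1\cdot e_2 .$$

Then $\kappa$ contains only the modes $\pm1$, and $\partial_se_r=-\lambda\kappa\mathbf t+\varpi e_\theta$. The map $(s,r,\theta)\mapsto\gamma+re_r$ gives tubular coordinates for $r<4r_0$, with a fixed $r_0<1/4$. We parametrize the free surface by

$$x=\gamma+\varepsilon(1+h)e_r,\qquad h=\varepsilon\eta,\qquad |\eta|_1\le1 .$$

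Away from the curve, $\partial_tu_\gamma=\nabla\Pi$, where

$$\Pi(y)=-\frac12\int_{\mathbb T}\gamma_t(s')\cdot\frac{\gamma_s(s')\times(y-\gamma(s'))}{|y-\gamma(s')|^3}\,ds'.$$

Indeed, $\omega=\operatorname{curl}u_\gamma$ satisfies $\omega_t=\operatorname{curl}(\gamma_t\times\omega)$, so $\partial_tu_\gamma$ is the Leray projection of $\gamma_t\times\omega$.

**Lemma 2.1.** *For admissible $\gamma$ and $r=\varepsilon(1+h)$,*

$$W_\mu=\tfrac L2B+O(1),\qquad \Pi(x)+\gamma_t\cdot u_\gamma(x)=O(L),$$

$$u_\gamma(x)=\frac{e_\theta}r+\frac\kappa2e_\theta+W_\mu-\frac B4+O(\varepsilon L).$$

*Proof.* For $|\sigma|\le\pi$, let $\delta_\sigma g=g(\cdot+\sigma)-g$, and put

$$\Delta=\delta_\sigma\gamma,\quad N_\sigma=\Delta\times\gamma_s(\cdot+\sigma),\quad R^2=r^2+|\Delta|^2,\quad R_0^2=r^2+\lambda^2\sigma^2 .$$

Thus $W_r=\frac12\int N_\sigma R^{-3}d\sigma$. Taylor's formula and the chord-arc condition give

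$$e_r\cdot\Delta=\tfrac12\lambda^2\sigma^2\kappa+O(|\sigma|^3),\quad N_\sigma=\tfrac12\lambda^3\sigma^2B+O(|\sigma|^3),\quad R^{-1}=R_0^{-1}(1+O(\sigma^2)),$$

and $R_0^{-1}=O((\varepsilon+|\sigma|)^{-1})$. Derivatives are taken at fixed $\sigma$, so they do not change the size of any term. The formula for $W_\mu$ follows.

The numerator in $u_\gamma(x)$ is

$$N_\sigma+r\big(\lambda e_\theta+\sigma\lambda^2K\times e_r+O(\sigma^2)\big).$$

Since $|x-\gamma(s+\sigma)|^2=R^2-2re_r\cdot\Delta$, we have

$$|x-\gamma(s+\sigma)|^{-3}=R^{-3}(1+O(\varepsilon))=R_0^{-3}\Big(1+\frac{3r\lambda^2\sigma^2\kappa}{2R_0^2}+O(\varepsilon^2+\sigma^2)\Big).$$

Use the first expression for the term $N_\sigma$ and the second for the rest. Terms odd in $\sigma$ drop out, and $\int_{\mathbb R}y^2(1+y^2)^{-5/2}dy=2/3$. We obtain

$$u_\gamma(x)=W_r+e_\theta/r+\kappa e_\theta/2+O(\varepsilon L).$$

The same integral gives $r\partial_rW_r=-\frac32r^2\int N_\sigma R^{-5}d\sigma=-B/2+O(\varepsilon)$ for $r\approx\varepsilon$. Hence $W_r=W_\mu-B/4+O(\varepsilon)$.

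Finally, the integrand of $\Pi+\gamma_t\cdot u_\gamma$ contains the factor $\delta_\sigma\gamma_t=O(L|\sigma|)$. It is therefore $O(L|\sigma|(\varepsilon+\sigma^2)(\varepsilon+|\sigma|)^{-3})$, and its integral is $O(L)$. ∎

## 3. The filament equation

**Lemma 3.1.** *For small $\varepsilon$ and every smooth $f:[0,T]\times\mathbb T\to\mathbb R^3$ with $|f|_{12}\le1$, the problem*

$$\gamma_t=W_\mu[\gamma]+f+v\gamma_s,\quad |\gamma_s|=\lambda(\tau),\quad v|_{s=0}=0,\quad\gamma|_{\tau=0}=\gamma^0|_{\tau=0}\tag{3.1}$$

*has a unique smooth solution for $\tau\in[0,T]$. It is admissible and depends continuously on $f$. Moreover, $\gamma=O(1)$, $v=O(1)$ and $\sup_\tau\|\gamma-\gamma^0\|_{H^2}\le C/L$.*

*Proof.* The term $v\gamma_s$ only reparametrizes the curve. Without it, and with $f$ evaluated at normalized arclength, (3.1) is an ODE in each $C^k(\mathbb T)$, $k\ge1$. This gives local existence, uniqueness and continuous dependence, so it suffices to prove a priori bounds. In this proof primes denote $\partial_s$, and $\delta=\delta_\sigma$. The constraint gives

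$$\lambda^2v'=\lambda\lambda_t-\gamma'\cdot(W_\mu+f)',\tag{3.2}$$

where $\lambda_t$ is determined by periodicity of $v$.

Let $k\ge12$, $Y=\partial_s^k\gamma$ and $E=1+\|\gamma\|_{H^k}$. While $\gamma$ is admissible, we claim that

$$\int Y\cdot Y_t\,ds\lesssim LE^2,\tag{3.3}$$

with a constant depending on $\|\gamma\|_{H^{k-1}}$ and $\|f\|_{H^k}$.

*A cancellation.* Differentiating $|\gamma'|^2=\lambda^2$ a total of $k-1$ times gives

$$\|\gamma'\cdot Y\|_{H^1}\lesssim E,\qquad\text{hence}\qquad\|\gamma'\cdot\delta Y\|_{L^2}\lesssim|\sigma|E.\tag{3.4}$$

Write $\gamma''=\gamma'\times w$ with $w=\gamma''\times\gamma'/\lambda^2$. For $Y_a=Y(\cdot+a)$ with $|a|\le|\sigma|$,

$$\det(\gamma'',\delta Y,Y_a)=(\gamma'\cdot\delta Y)(w\cdot Y_a)-(\gamma'\cdot Y_a)(w\cdot\delta Y).$$

In the last term, replace $\gamma'\cdot Y_a$ by $(\gamma'\cdot Y)(\cdot+a)$, with error $\lesssim|\sigma||Y_a|$. Then integrate and move the difference operator off $Y$. By (3.4),

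$$\Big|\int\det(\gamma'',\delta Y,Y_a)\,ds\Big|\lesssim|\sigma|E^2.\tag{3.5}$$

*The principal part.* Write $(|\Delta|^2+\mu^2)^{-3/2}=\varrho_\sigma(1+m_\sigma)$, where

$$\varrho_\sigma=(\lambda^2\sigma^2+\mu^2)^{-3/2},\quad m_\sigma=(1+z)^{-3/2}-1,\quad z=\frac{|\Delta|^2-\lambda^2\sigma^2}{\lambda^2\sigma^2+\mu^2}.$$

Note that $\int\sigma^2\varrho_\sigma d\sigma\lesssim L$. We have $N_\sigma+N_{-\sigma}=\mathfrak B(\gamma,\gamma')$, where

$$\mathfrak B(g_1,g_2)=(\delta_\sigma g_1+\delta_{-\sigma}g_1)\times g_2+\delta_\sigma g_1\times\delta_\sigma g_2+\delta_{-\sigma}g_1\times\delta_{-\sigma}g_2 .$$

So the part of $W_\mu$ without $m_\sigma$ satisfies (3.3) if each

$$I_j=\int Y\cdot\mathfrak B(\partial^j\gamma,\partial^{k+1-j}\gamma)\,ds,\qquad 0\le j\le k,$$

obeys $|I_j|\lesssim\sigma^2E^2$. For $2\le j\le k-2$ this is immediate. For the other terms, a shift of variable gives

$$\int Y\cdot\mathfrak B(g_1,g_2)=\int\delta g_1\cdot(\delta g_2\times Y+\delta Y\times g_2).$$

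Consequently, integrating by parts in $I_0$,

$$-I_0=\tfrac12I_1=-I_k=\int\det(\delta\gamma',\delta Y,Y),\qquad I_{k-1}=\int_0^\sigma\!\!\int Y_a\cdot(\delta\gamma''\times Y+\delta Y\times\gamma'')\,ds\,da .$$

Since $|\delta\gamma'-\sigma\gamma''|\lesssim\sigma^2$, the required bounds follow from (3.5).

*The remainder.* We have

$$\lambda^2\sigma^2-|\Delta|^2=\frac12\int_0^\sigma\!\!\int_0^\sigma|\gamma'(s+a)-\gamma'(s+a')|^2\,da\,da'.$$

Thus derivatives of $z$, $m_\sigma$ and $N_\sigma$ of order at most $k/2$ are $\lesssim\sigma^2$ in $L^\infty$. Also $\|z\|_{H^k}+\|m_\sigma\|_{H^k}\lesssim E$; here the top term $\Delta\cdot\delta Y$ is controlled by (3.4). Leibniz's rule gives

$$\|\partial_s^k(m_\sigma N_\sigma)-m_\sigma\Delta\times Y'(\cdot+\sigma)\|_{L^2}\lesssim\sigma^2E .$$

In the remaining term, write $Y'(s+\sigma)=\partial_\sigma Y(s+\sigma)$ and integrate by parts in $\sigma$, using $|\partial_\sigma(\varrho_\sigma m_\sigma\Delta)|\lesssim\sigma^2\varrho_\sigma$. Therefore $\|\int\varrho_\sigma m_\sigma N_\sigma d\sigma\|_{H^k}\lesssim LE$.

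*The tangential term.* We have $\|N_\sigma\|_{H^{k-2}}\lesssim\sigma^2E$. The identity $\gamma'\cdot N_\sigma=\det(\gamma',\Delta-\sigma\gamma',\delta\gamma')$ gives $\|\gamma'\cdot N_\sigma\|_{H^{k-1}}\lesssim\sigma^2E$. Using $\gamma'\cdot W_\mu'=(\gamma'\cdot W_\mu)'-\gamma''\cdot W_\mu$ in (3.2), we get $\|v\|_{H^{k-1}}\lesssim LE$, and likewise $\|v\|_{H^{k-2}}\lesssim L$.

The extreme terms in $\int Y\cdot\partial^k(v\gamma')$ are $\int vY\cdot Y'$ and $\int(\partial^kv)\,\gamma'\cdot Y$. One integration by parts and (3.4) control both. The other terms are bounded directly. This proves (3.3).

*Conclusion.* As long as $\|\gamma-\gamma^0\|_{H^{11}}$ stays below a small constant, (3.3) bounds $\gamma$ in $H^{12}$ for $\tau\le T$. Since $W_\mu=\frac L2B+O(1)$ and $\gamma'\cdot B'=0$, equation (3.2) bounds $\lambda_t$ and $\|v\|_{H^2}$. Thus $\|\gamma_\tau-\gamma'\times\gamma''\|_{H^2}\le C/L$.

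The difference $y=\gamma'-(\gamma^0)'$ then satisfies

$$y_\tau=\gamma'\times y''+y\times(\gamma^0)'''$$

up to an error of size $C/L$ in $H^1$. Testing with $y-y''$ and applying Gronwall's inequality gives $\|y\|_{H^1}\le C/L$, and then $\|\gamma-\gamma^0\|_{H^2}\le C/L$. Interpolation with $H^{12}$ closes the bootstrap.

Induction on $k$ in (3.3) bounds all spatial derivatives. By (3.1), each $\tau$-derivative costs two $s$-derivatives. So $\gamma=O(1)$, and (3.2) gives $v=O(1)$. ∎

## 4. The Dirichlet–Neumann operator of a thin tube

Write $x_\theta\times x_s=Jn$, where the unit normal $n$ points into the fluid. Given $\psi$ on $\mathbb T^2$, let $\varphi$ be the decaying harmonic function in $\Omega$ with $\varphi\circ x=\psi$. Set $G\psi=-J\partial_n\varphi$. In $L^2(ds\,d\theta)$,

$$\langle G\psi,\psi\rangle=\int_\Omega|\nabla\varphi|^2=:\|\psi\|_{\mathfrak h}^2 .$$

This defines a Hilbert space $\mathfrak h$. We write $O_{\mathfrak h}(a)$ for a form, or an operator $\mathfrak h\to\mathfrak h^*$, of norm at most $Ca$. Unmarked norms are $L^2$ norms or $L^2$ operator norms. Let $G^\circ$ be the operator for $h=0$.

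### A fixed domain

Let $\chi(r)$ be a cutoff equal to $1$ for $r\le2r_0$ and to $0$ for $r\ge3r_0$. Put $\chi_\varepsilon(r)=\chi(2r_0r/\varepsilon)$. Let $\Omega_*$ be the exterior of the tube of radius $\varepsilon$ around $\gamma^0(0,\cdot)$.

By isotopy extension for $\gamma^0$, followed by a cut-off correction, there are diffeomorphisms of $\mathbb R^3$ that match the tubular coordinates of $\gamma^0(0,\cdot)$ and $\gamma(\tau,\cdot)$ on $r<3r_0$. They equal the identity far away and have bounded derivatives. Composing with $r\mapsto r+\varepsilon\chi_\varepsilon(r)h$ maps $\Omega_*$ onto $\Omega$.

The Dirichlet form becomes $\mathfrak a(\varphi,\zeta)=\int_{\Omega_*}M\nabla\varphi\cdot\nabla\zeta$ on $\dot H^1(\Omega_*)$, with $M$ uniformly elliptic. In particular, the norms $\|\cdot\|_{\mathfrak h}$ for different $\gamma,h,\tau$ are uniformly equivalent. When $h=0$, the density of $\mathfrak a(\varphi,\varphi)$ in the tube, with respect to $r\,dr\,d\theta\,ds$, is

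$$\lambda(1-r\kappa)\Big(\varphi_r^2+\frac{\varphi_\theta^2}{r^2}\Big)+\frac{(\varphi_s-\varpi\varphi_\theta)^2}{\lambda(1-r\kappa)}.\tag{4.1}$$

A nonzero $h$ changes $M$ by at most $C\|h\|_{C^1}$, and only in $r<2\varepsilon$.

**Differentiation principle.** Regard $\mathfrak a$ as an operator from $\dot H^1$ to its dual. Then $G^{-1}=\operatorname{tr}\circ\,\mathfrak a^{-1}\circ\operatorname{tr}^*$. If $M$ depends on parameters, it follows that derivatives of $G:\mathfrak h\to\mathfrak h^*$ and of $G^{-1}$ are bounded, uniformly in $\varepsilon$, by sums of products of sup norms of derivatives of $M$.

The same applies to Lie derivatives of the form $G$ along a vector field on $\mathbb T^2$: extend the field to $\Omega_*$ and use its flow as a parameter. The fields $\chi\partial_s$ and $\chi\partial_\theta$ are smooth and preserve $r$. Hence all $\tau$-derivatives of $G^{\pm1}$, and all their iterated commutators with $\partial_s,\partial_\theta$, are uniformly bounded.

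### Basic inequalities

Sobolev's inequality away from the tube and integration in $r$ give $\|\varphi\|_{L^2(r<3r_0)}\le C\|\nabla\varphi\|$. They also give $\|\varphi(r,\cdot)\|_{L^2(\mathbb T^2)}\le CL^{1/2}\|\nabla\varphi\|$. For the nonzero modes, apply

$$\int_\varepsilon^R(g_r^2+g^2/r^2)\,r\,dr\ge\tanh(\log(R/\varepsilon))\,g(\varepsilon)^2$$

with $R=\varepsilon^{1/2}$ in (4.1). We obtain

$$\|\psi\|\le CL^{1/2}\|\psi\|_{\mathfrak h},\qquad \langle G^\circ\psi,\psi\rangle\ge\lambda(1-C\varepsilon^{1/2})\|\psi-\bar\psi\|^2.\tag{4.2}$$

Consequently, multiplication by a function $g$ defines a form that is

$$O_{\mathfrak h}(L\|g\|_\infty)\ \text{ in general},\qquad O_{\mathfrak h}(L^{1/2}\|g\|_\infty)\ \text{ if }\bar g=0.\tag{4.3}$$

Extending $g$ to $\Omega_*$ as $\chi\bar g+\chi_\varepsilon(g-\bar g)$ shows that

$$\|g\psi\|_{\mathfrak h}\le C\big(\|g\|_{C^1}+L^{1/2}\|g_\theta\|_{C^1}\big)\|\psi\|_{\mathfrak h}.\tag{4.4}$$

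By the usual trace theorem, the norms of $\mathfrak h$ and $H^{1/2}(\mathbb T^2)$ agree up to powers of $\varepsilon$. Rotations in $\theta$, and hence projections onto modes, are uniformly bounded on $\mathfrak h$.

**Lemma 4.1.** *If $g=O(1)$, then $G^{-1}g=O(L)$ and $\partial_\theta G^{-1}g=O(L^{1/2})$. If also $\bar g=0$, then*

$$G^{-1}g=\lambda^{-1}|\partial_\theta|^{-1}g+O(\varepsilon L).$$

*Proof.* By (4.2) and the differentiation principle, every derivative of $G^{-1}g$ has $\mathfrak h$-norm at most $CL^{1/2}$. Another use of (4.2), with Sobolev embedding, gives the first assertion.

If $\bar g=0$, take

$$\varphi_0=\chi(r)\sum_{m\neq0}\frac{g_m(\tau,s)}{\lambda|m|}\Big(\frac\varepsilon r\Big)^{|m|}e^{im\theta}.$$

Apart from the cutoff, this solves the Neumann problem in each normal plane. The function $\varphi_0$ and its $(\tau,s,\theta)$-derivatives satisfy $r|\nabla\varphi_0|+|\partial_s\varphi_0|\le C\varepsilon/r$. By (4.1), the functional $\zeta\mapsto\mathfrak a(\varphi_0,\zeta)-\langle g,\operatorname{tr}\zeta\rangle$ and its derivatives therefore have norm at most

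$$C\|\varepsilon/r\|_{L^2(\varepsilon<r<3r_0)}\le C\varepsilon L^{1/2}.$$

Invert $\mathfrak a$ and use (4.2). ∎

### Angular structure

An operator $Q$ has *frequency $n$* if $[\partial_\theta,Q]=inQ$.

**Lemma 4.2.** *We have $[\partial_\theta,G^\circ]=Q_1+Q_{-1}+O_{\mathfrak h}(\varepsilon^2L^{3/2})$, where $Q_{\pm1}=O_{\mathfrak h}(\varepsilon L^{1/2})$ has frequency $\pm1$.*

*Proof.* Put $X=\chi\partial_\theta$ and $\mathfrak b(\varphi,\zeta)=-\mathfrak a(X\varphi,\zeta)-\mathfrak a(\varphi,X\zeta)$. This is a form in $\nabla\varphi,\nabla\zeta$ with coefficients supported in $r\le3r_0$. By (4.1), $\mathfrak b=\mathfrak b_1+\mathfrak b_2$, where the coefficients of $\mathfrak b_1$ are bounded by $Cr$ and have modes $\pm1$, and those of $\mathfrak b_2$ are bounded by $Cr^2$. If $\varphi,\tilde\varphi$ are the harmonic extensions of $\psi,\tilde\psi$, then

$$\langle[\partial_\theta,G^\circ]\psi,\tilde\psi\rangle=\mathfrak b(\varphi,\tilde\varphi).$$

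Normalize $\|\psi\|_{\mathfrak h}=\|\tilde\psi\|_{\mathfrak h}=1$.

*A model extension.* Let $\mathfrak a_0$ be the rotation-invariant form (4.1) with $\kappa=0$, taken on all of $r>\varepsilon$. Suppose $\psi$ has only modes $|m|\ge m_0$, where $m_0\in\{1,2\}$. Let $\hat\varphi$ be its $\mathfrak a_0$-minimizing extension with the same modes, and let $\mathcal E(R)$ be its energy in $r>R$. Comparison with $\chi\varphi$ gives $\mathcal E(\varepsilon)\le C$. Integration by parts gives

$$\mathcal E(R)=-\lambda R\int_{r=R}\hat\varphi\hat\varphi_r\,d\theta\,ds\le-\frac R{2m_0}\mathcal E'(R).$$

Thus $\mathcal E(R)\le C(\varepsilon/R)^{2m_0}$. It follows that $\varphi_0=\chi(2r)\hat\varphi$ satisfies

$$\|r^{m_0}\nabla\varphi_0\|\le C\varepsilon^{m_0}L^{1/2},\qquad|\mathfrak a_0(\varphi_0,\zeta)|\le C\varepsilon^{m_0}\|\nabla\zeta\|\quad\text{if }\operatorname{tr}\zeta=0.\tag{4.5}$$

*Both functions have mean zero.* The difference $e=\varphi-\varphi_0$ has zero trace and satisfies $\mathfrak a(e,e)=-\mathfrak a(\varphi_0,e)$. By (4.5), $\|\nabla e\|\le C\varepsilon L^{1/2}$. Hence

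$$|\mathfrak b(\varphi,\tilde\varphi)-\mathfrak b_1(\varphi_0,\tilde\varphi_0)|\le C\varepsilon^2L .$$

The form $\mathfrak b_1(\varphi_0,\tilde\varphi_0)$ has frequencies $\pm1$ and size at most $C\varepsilon L^{1/2}$.

*One function is independent of $\theta$.* If both are, the commutator form vanishes. By symmetry, suppose $\psi=\bar\psi$ and $\tilde\psi$ has modes $|m|\ge m_0$. Put $g=X\varphi$. Then

$$\langle[\partial_\theta,G^\circ]\psi,\tilde\psi\rangle=-\mathfrak a(\varphi,X\tilde\varphi_0)=\mathfrak b(\varphi,\tilde\varphi_0)+\mathfrak a(g,\tilde\varphi_0).\tag{4.6}$$

The function $g$ has zero trace and zero mean. It satisfies $\mathfrak a(g,\zeta)=-\mathfrak b(\varphi,\zeta)$ whenever $\operatorname{tr}\zeta=0$, so $\|\nabla g\|\le C$. By (4.5), the expression (4.6) is at most $C\varepsilon L^{1/2}$. This handles the modes $\pm1$ of $\tilde\psi$.

For $m_0=2$ we use an Agmon-type weight. Let $\alpha=1-1/L$, $\hat g=r^{-\alpha}g$ and $\zeta=r^{-2\alpha}g$. Since $\hat g$ has mean zero,

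$$\mathfrak a_0(g,\zeta)=\mathfrak a_0(\hat g,\hat g)-\alpha^2\lambda\int\frac{\hat g^2}{r^2}\,r\,dr\,d\theta\,ds\ge(1-\alpha^2)\,\mathfrak a_0(\hat g,\hat g).$$

The equation for $g$ bounds the left side by $C\|r\nabla\zeta\|\le C\|\nabla\hat g\|$. As $r^{-1}\le e\,r^{-\alpha}$ for $r\ge\varepsilon$, we conclude that $\|r^{-1}\nabla g\|\le CL$. Wirtinger's inequality gives the same bound for $r^{-1}\nabla(\varphi-\bar\varphi)$ on $r<2r_0$.

Finally, $\mathfrak b_1(\bar\varphi,\tilde\varphi_0)=0$. So (4.6) is bounded by $C\varepsilon^2+CL\|r^2\nabla\tilde\varphi_0\|\le C\varepsilon^2L^{3/2}$. ∎

## 5. An approximate solution

Given $(\gamma,h)$, set

$$\psi=G^{-1}\big(Jn\cdot(u_\gamma(x)-x_t)\big),\qquad u=u_\gamma+\nabla\varphi,\qquad P=\frac1{2\varepsilon^2}-\Pi-\varphi_t-\frac{|u|^2}2,$$

where $\varphi$ is the harmonic extension of $\psi$. These satisfy every condition in (1.1) except $P=0$ on $\Sigma$. The problem is therefore reduced to

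$$F(\gamma,h):=-\varepsilon^2P\circ x=0 .$$

The relative velocity $w=u\circ x-x_t$ is tangent to $\Sigma$. Define a vector field $V$ on $\mathbb T^2$ by $\varepsilon^2w=V^sx_s+V^\theta x_\theta$.

**Lemma 5.1.** *Let $\gamma$ solve (3.1), let $h=\varepsilon\eta$, and put $\ell=(|\partial_\theta|-1)\eta-2f\cdot e_\theta$. Then*

$$F=\varepsilon\ell-\tfrac12\varepsilon^2|\gamma_t|^2+O(\varepsilon^2L^{3/2}),\qquad V^\theta=1+\varepsilon(\ell-\eta)+O(\varepsilon^2L^{3/2}),$$

*and $V^s=O(\varepsilon^2)$, $\partial_\theta V^s=O(\varepsilon^3L)$.*

*Proof.* We have $x_t=\gamma_t+O(\varepsilon L)$ and

$$x_\theta=\varepsilon(1+h)e_\theta+\varepsilon h_\theta e_r,\qquad x_s=\lambda(1-\varepsilon(1+h)\kappa)\mathbf t+\varepsilon(1+h)\varpi e_\theta+\varepsilon h_se_r .$$

Put $c=-B/4-f-v\gamma_s=O(1)$. Lemma 2.1 gives

$$u_\gamma(x)-x_t=\frac{e_\theta}{\varepsilon(1+h)}+\frac\kappa2e_\theta+c+O(\varepsilon L).$$

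Therefore

$$G\psi=\lambda\varepsilon(c\cdot e_r-\eta_\theta)+O(\varepsilon^2L).\tag{5.1}$$

The leading term has mean zero. By Lemma 4.1, $\psi=O(\varepsilon)$ and $\psi_\theta=\varepsilon(c\cdot e_\theta+|\partial_\theta|\eta)+O(\varepsilon^2L^{3/2})$. Since $\kappa/2+2c\cdot e_\theta=-2f\cdot e_\theta$, it follows that

$$w\cdot x_\theta=1+\varepsilon(\ell+\eta)+O(\varepsilon^2L^{3/2}),\qquad w\cdot x_s=\varpi+\lambda c\cdot\mathbf t+O(\varepsilon L).$$

The induced metric is

$$|x_\theta|^2=\varepsilon^2(1+2\varepsilon\eta+O(\varepsilon^2)),\quad x_\theta\cdot x_s=\varepsilon^2(\varpi+O(\varepsilon)),\quad|x_s|^2=\lambda^2+O(\varepsilon).$$

Solving for $V$ gives the stated $V^\theta$ and $V^s=\varepsilon^2c\cdot\mathbf t/\lambda+O(\varepsilon^3L)$. It also gives $\varepsilon^2|w|^2=1+2\varepsilon\ell+O(\varepsilon^2L^{3/2})$. Insert this and Lemma 2.1 into the identity

$$F=\varepsilon^2\big(\Pi+x_t\cdot u_\gamma+\psi_t+\tfrac12|w|^2-\tfrac12|x_t|^2\big)-\tfrac12 .\qquad∎$$

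We use standard smoothing operators $S_R$, obtained by Seeley extension in $\tau$ and a smooth Fourier cutoff at frequency $R$. They preserve modes and satisfy

$$\|S_Rg\|_{k+j}\le CR^j\|g\|_k,\qquad |S_Rg|_{k+j}\le CR^j|g|_k,\qquad\|g-S_Rg\|_k\le CR^{-j}\|g\|_{k+j}.$$

Write $g=O_*$ if $g=O(\varepsilon^2L^2)$ and $g_\theta=O(\varepsilon^2L^{3/2})$. By (4.4), multiplication by such a function has norm at most $C\varepsilon^2L^2$ on $\mathfrak h$.

**Proposition 5.2.** *For small $\varepsilon$ there are $f$ and $h_a=\varepsilon\eta$, with $f,\eta$ bounded in every $C^k$, such that $F(\gamma,h_a)=O(\varepsilon^N)$ for every $N$. Moreover,*

$$f\cdot e_\theta=O(\varepsilon L^{3/2}),\qquad h_a=O_*,\qquad V^\theta=1+O_* .$$

*Proof.* Consider smooth pairs $z=(f,\eta)$, where $\eta$ has no modes $\pm1$. By Lemmas 3.1 and 5.1,

$$\mathcal R(z):=\varepsilon^{-1}F-\ell=O(\varepsilon L^2).$$

Define $z^*=(f^*,\eta^*)$ by

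$$f^*=\frac1{2\pi}\int\mathcal R\,e_\theta\,d\theta,\qquad\eta^*=-(|\partial_\theta|-1)^{-1}\mathcal R,$$

with the inverse set to zero on the modes $\pm1$. Then

$$\varepsilon^{-1}F=(|\partial_\theta|-1)(\eta-\eta^*)-2(f-f^*)\cdot e_\theta.\tag{5.2}$$

Let $\mathcal Tz=S_Rz^*$, where $R^{d_0+1}=\varepsilon^{-1/2}$, and let $k_0=d_0+12$. The loss $d_0$ is independent of $k$. Hence there are increasing functions $C_k$ such that

$$|\mathcal Tz|_{k+1}\le\varepsilon^{1/4}C_k(|z|_k)\qquad\text{for }k\ge k_0,\ |z|_{k_0}\le1 .$$

Set $a_{k_0}=1$ and $a_{k+1}=C_k(a_k)$. For small $\varepsilon$, the continuous map $\mathcal T$ preserves the set

$$\{z:\ |z|_k\le a_k\text{ for all }k\ge k_0\},$$

which is convex and compact in $C^\infty$. The Schauder–Tychonoff theorem gives a fixed point.

At the fixed point, $z-z^*=(S_R-1)z^*=O(\varepsilon^N)$ for all $N$. By (5.2), the same holds for $F$. Lemma 5.1 now gives $\ell=\frac12\varepsilon|\gamma_t|^2+O(\varepsilon L^{3/2})$. Since $|\gamma_t|^2$ is independent of $\theta$, separating modes proves the remaining claims. ∎

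From now on this curve $\gamma=\gamma^\varepsilon$ is fixed, and $F(h)=F(\gamma,h)$.

## 6. An almost conserved action

In this section primes denote derivatives in the fast time $\hat t$. For a positive operator $S$, put $\|Q\|_S=\|S^{-1/2}QS^{-1/2}\|$. We use the Löwner–Heinz inequality: comparable positive forms have comparable fractional powers of order between $-1$ and $1$.

**Proposition 6.1.** *Let $A(\hat t)$ be real self-adjoint operators on $L^2(\mathbb T^2)$, continuously differentiable as forms on their common form domain $H^{1/2}$. Assume:*

*(A1) $A\ge c/L$, and $\langle Aq,q\rangle\ge(1-\varepsilon^{1/4})\|q\|^2$ whenever $\bar q=0$.*

*(A2) $[\partial_\theta,A]=Q_1+Q_{-1}+Q_*$, where $Q_{\pm1}$ has frequency $\pm1$, $\|Q_{\pm1}\|_A\le C\varepsilon L^{1/2}$ and $\|Q_*\|_A\le C\varepsilon^2L^2$.*

*(A3) $\|A'-[\partial_\theta,A]\|_A\le C\varepsilon^2L$.*

*Then for small $\varepsilon$ there are time-dependent norms $\mathcal N(q,p)$, uniformly equivalent to $\|A^{1/4}q\|+\|A^{-1/4}p\|$, such that smooth real solutions of $q'=p+g_1$, $p'=-Aq+g_2$ satisfy*

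$$\mathcal N(q,p)'\le C\varepsilon^2L^2\mathcal N(q,p)+\mathcal N(g_1,g_2).$$

*Proof.* We construct an approximate solution of the Riccati equation $Z'+Z^2+A=0$.

*Step 1: expansion of the square root.* Let $A_n$ be the component of $A$ of frequency $n$, obtained by averaging over rotations. By (A2) and (A3),

$$\|A-A_0\|_{A_0}+\|A_{\pm1}\|_{A_0}\le C\varepsilon L^{1/2},\qquad\|A_n'-inA_n\|_{A_0}\le C\varepsilon^2L,\tag{6.1}$$

and $\|A'-iA_1+iA_{-1}\|_{A_0}\le C\varepsilon^2L^2$.

Put $\Lambda=A_0^{1/2}$. It preserves modes. By (A1), $\Lambda\ge\delta:=(c/L)^{1/2}$ on even modes, and $\Lambda\ge1-\varepsilon^{1/4}$ on odd modes.

Differentiate the formula $S^{1/2}=\frac2\pi\int_0^\infty(1-z^2(S+z^2)^{-1})\,dz$ with respect to $S$, and use

$$\int_0^\infty z^2\|S^{1/2}(S+z^2)^{-1}q\|^2dz=\frac\pi4\|S^{1/4}q\|^2 .$$

This shows that the first two differentials of the square root are uniformly bounded from $\|\cdot\|_S$ to $\|\cdot\|_{S^{1/2}}$. The first differential at $A_0$ is $\mathcal S(Q)=\int_0^\infty e^{-z\Lambda}Qe^{-z\Lambda}dz$. Hence

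$$\|A^{1/2}-\Lambda\|_\Lambda\le C\varepsilon L^{1/2},\qquad\Big\|(A^{1/2})'-\sum_{n=\pm1}in\,\mathcal S(A_n)\Big\|_\Lambda\le C\varepsilon^2L^2.\tag{6.2}$$

*Step 2: the small divisor.* For $n=\pm1$ and $Q$ of frequency $n$, set

$$T_n(Q)=\int_0^\infty(1-e^{-nz})\,e^{-z\Lambda}Qe^{-z\Lambda}\,dz .$$

We claim that, for $|a|\le\frac12$,

$$\|\Lambda^aT_n(Q)\Lambda^{-1/2}\|+\|\Lambda^{-1/2}T_n(Q)\Lambda^a\|\le CL^{1/4}\|Q\|_{A_0}.\tag{6.3}$$

Write $Q=\Lambda\tilde Q\Lambda$, so that $\|\tilde Q\|=\|Q\|_{A_0}$. On $z\le1$ we have $|1-e^{-nz}|\le Cz$. This part is bounded by Cauchy–Schwarz and the spectral estimates

$$\int_0^1z^2\|\Lambda^{1+a}e^{-z\Lambda}q\|^2dz\le C\|q\|^2,\qquad\int_0^\infty\|\Lambda^{1/2}e^{-z\Lambda}q\|^2dz=\tfrac12\|q\|^2 .$$

On $z\ge1$ we have $|1-e^{-nz}|\le e^z$. The operator $\tilde Q$ exchanges even and odd modes, so exactly one of the two semigroups acts on odd modes. For $\frac12\le a'\le\frac32$,

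$$\|\Lambda^{a'}e^{-z\Lambda}\|_{\rm odd}\le Ce^{-(1-\varepsilon^{1/4})z},\qquad\|\Lambda^{a'}e^{-z\Lambda}\|_{\rm even}\le Cz^{-1/2}e^{-\delta z/2}.$$

The remaining integral is at most $C\int_1^\infty z^{-1/2}e^{-\delta z/4}dz\le CL^{1/4}$. This proves (6.3).

Define $Z_n=-iT_n(A_n)$. Integration by parts in $z$ gives

$$\Lambda Z_n+Z_n\Lambda+nZ_n=-in\,\mathcal S(A_n).\tag{6.4}$$

*Step 3: the time derivative.* We claim that

$$\|Z_n'-inZ_n\|_\Lambda\le C\varepsilon^2L^{5/4}.\tag{6.5}$$

When the derivative falls on $A_n$, this follows from (6.1) and (6.3). It remains to differentiate the semigroups.

Work on the even or the odd modes, and let $\omega_0$ be the corresponding lower bound for $\Lambda$. On the contour $w=\omega_0-\delta/8+|y|+iy$, $y\in\mathbb R$, suitably oriented, we have

$$e^{-z\Lambda}=\frac1{\pi i}\int we^{-zw}(w^2-A_0)^{-1}dw,\qquad\|\Lambda^a(w^2-A_0)^{-1}\|\le CL(1+|w|)^{a-2}\quad(0\le a\le2).$$

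Differentiating the resolvent and using $\|A_0'\|_{A_0}\le C\varepsilon^2L$ gives

$$\|\Lambda^{-1/2}(e^{-z\Lambda})'\Lambda\|\le C\varepsilon^2L^3z^{-1/2}e^{-(\omega_0-\delta/8)z}.$$

Also $\|\Lambda^{1/2}e^{-z\Lambda}\|\le CLz^{-1/2}e^{-(\omega_0-\delta/8)z}$. The even and odd decay rates add up to at least $1+\delta/2$. So these terms contribute at most

$$C\varepsilon^3L^{9/2}\int_0^\infty\min(z,1)\,z^{-1}e^{-\delta z/2}dz\le C\varepsilon^3L^5 .$$

This proves (6.5).

*Step 4: the action.* Let $Z=iA^{1/2}+Z_1+Z_{-1}$. Its Riccati error is

$$\mathcal E:=Z'+Z^2+A=i(A^{1/2})'+\sum_{n=\pm1}\big(Z_n'+iA^{1/2}Z_n+iZ_nA^{1/2}\big)+(Z_1+Z_{-1})^2 .$$

The first-order terms cancel by (6.2), (6.4) and (6.5). By (6.3), the quadratic terms have norm at most $C\varepsilon^2L^{3/2}$. Thus $\|\mathcal E\|_\Lambda\le C\varepsilon^2L^2$.

The operator $Z$ equals its transpose, so $Z=X+iY$ with $X,Y$ real and symmetric. Moreover, $\|X\|_\Lambda+\|Y-\Lambda\|_\Lambda\le C\varepsilon L^{3/4}$. Put $y=p-Zq$ and

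$$\mathcal N^2=\langle Y^{-1}y,y\rangle=\langle Y^{-1}(p-Xq),p-Xq\rangle+\langle Yq,q\rangle .$$

This norm has the stated equivalence. Without forcing, $y'=-Zy-\mathcal Eq$. Since $\operatorname{Im}\mathcal E=Y'+XY+YX$, setting $\tilde y=Y^{-1}y$ gives

$$(\mathcal N^2)'=-\langle(\operatorname{Im}\mathcal E)\tilde y,\tilde y\rangle-2\operatorname{Re}\langle\mathcal Eq,\tilde y\rangle\le C\|\mathcal E\|_\Lambda\,\mathcal N^2 .$$

The forcing is handled by Cauchy–Schwarz. ∎

## 7. The linearized problem

Below, $M_k$ denotes a quantity of the form $\varepsilon^{-C_k}$.

**Proposition 7.1.** *There is an integer $d$ such that the following holds for small $\varepsilon$ and all smooth $h$ with $\|h-h_a\|_d\le\varepsilon^3$.*

*(i) $\|F(h)\|_k\le M_k(1+\|h\|_{k+d})$, $\ \|F'(h)\dot h\|_0\le M_0\|\dot h\|_d$, and $\|F''(h)[\dot h,\dot h]\|_0\le M_0\|\dot h\|_d^2$.*

*(ii) For smooth $g$, the equation $F'(h)\dot h=g$ has a smooth solution with $\dot h=\dot h_\tau=0$ at $\tau=0$, and*

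$$\|\dot h\|_k\le M_k\big(\|g\|_{k+d}+\|h\|_{k+d}\|g\|_0\big).$$

*Proof.* Apart from $G^{-1}$, the ingredients of $F$ and $V$ are smooth functions of $(\tau,s,\theta)$, of $h$ and of its derivatives, with bounds polynomial in $1/\varepsilon$. By the differentiation principle and interpolation, a derivative of $G^{\pm1}$ of order $k$ has norm at most $M_k(1+\|h\|_{k+1})$ from $H^{\pm1/2}$ to $H^{\mp1/2}$. The principle also covers variations of $h$. Leibniz's rule, Sobolev embedding and interpolation now give (i), and the same tame bound for $V$.

In Steps 1–3, $O(\cdot)$ refers only to a fixed finite number of derivatives. If $d$ is large, Lemma 5.1 and Proposition 5.2 give

$$h=O_*,\qquad V^\theta=1+O_*,\qquad V^s=O(\varepsilon^2),\qquad\partial_\theta V^s=O(\varepsilon^3L).\tag{7.1}$$

*Step 1: linearization.* Let $D=\partial_{\hat t}+V\cdot\nabla$, where $\partial_{\hat t}=\frac12\varepsilon^2L\partial_\tau$. This is the material derivative in fast time, so $\varepsilon^4(\nabla P)\circ x=-D^2x$.

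We use Alinhac's good unknown, as in [14]. Let $\phi$ be the trace of the Eulerian variation $\dot\varphi$ of the potential, and set

$$\rho=j\dot h,\qquad j=\lambda(1+h)(1-\varepsilon(1+h)\kappa),\qquad b=-\frac{e_r\cdot D^2x}{\varepsilon j}.$$

Then $F'(h)\dot h=g$ is equivalent to

$$D\rho+\rho\operatorname{div}V+G\phi=0,\qquad D\phi-b\rho=g.\tag{7.2}$$

The second equation follows from

$$F'(h)\dot h=\varepsilon^2(\dot\varphi_t+u\cdot\nabla\dot\varphi)-\varepsilon^3\dot h\,e_r\cdot\nabla P .$$

For the first, write $\partial_t+u\cdot\nabla$ in tubular coordinates as $\partial_t+U^i\partial_i+U^r\partial_r$, with $i\in\{s,\theta\}$. This field preserves the density $\mathcal J=\lambda r(1-r\kappa)$. On $r=R:=\varepsilon(1+h)$, the kinematic condition is $\mathcal J(R_t+U^i\partial_iR-U^r)=0$. By incompressibility, its variation with respect to $R$ is $\partial_t(\mathcal J\dot R)+\partial_i(\mathcal JU^i\dot R)$, with derivatives taken along the surface. Here $\mathcal J\dot R=\varepsilon^2\rho$ and $U^i=\varepsilon^{-2}V^i$. The variation of $u$ contributes $G\phi$.

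Next we compute $b$. By (7.1) and $e_r\cdot\gamma_s=0$, we have $e_r\cdot D^2\gamma=O(\varepsilon^4L^2)$ and $De_r=V^\theta e_\theta+O(\varepsilon^2L)$. Hence

$$jb=(1+h)|De_r|^2-D^2h+O(\varepsilon^3L^2)=1+O_*,\qquad b=\lambda^{-1}(1+\varepsilon\kappa+O_*).$$

Introduce

$$\mathcal D=D+\tfrac12\operatorname{div}V,\quad\beta=\tfrac12(\operatorname{div}V-D\log b),\quad q=b^{-1/2}\phi,\quad p=b^{1/2}\rho+\beta q .$$

With $g_1=b^{-1/2}g$, system (7.2) becomes

$$\mathcal Dq=p+g_1,\qquad\mathcal Dp=-\mathcal Aq+\beta g_1,\qquad\mathcal A=b^{1/2}Gb^{1/2}-a,\tag{7.3}$$

where $a=D\beta+\beta^2$. Since $\beta=-\frac12\varepsilon\kappa_\theta+O(\varepsilon^2L^{3/2})$, we have $a=\frac12\varepsilon\kappa+O(\varepsilon^2L^{3/2})$.

By (4.3) and (4.4), the forms $\mathcal A$ and $G$ are uniformly comparable. For fixed $\varepsilon$, $\mathcal A$ is a smooth family of positive self-adjoint elliptic operators of order one. So (7.3) with zero initial data has a smooth solution by standard linear theory. By (7.2), it has $\rho=\rho_\tau=0$ initially. It remains to estimate this solution.

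*Step 2: averaging the particle flow.* We claim that for $0\le\hat t\le2T/(\varepsilon^2L)$ there are diffeomorphisms $\Xi=\mathrm{id}+\xi$ of $\mathbb T^2$ carrying the trajectories of a field

$$\bar V=\bar V^s\partial_s+(1+\omega)\partial_\theta$$

to those of $V$. The coefficients $\bar V^s=O(\varepsilon^2)$ and $\omega=O(\varepsilon^2L^2)$ are independent of $\theta$, and in $C^5(\mathbb T^2)$,

$$\xi^\theta=O(\varepsilon^2L^{3/2}),\qquad\xi^s=O(\varepsilon^3L),\qquad\partial_{\hat t}\xi=O(\varepsilon^{7/2}).\tag{7.4}$$

Let $\tilde V$ be the mean-zero part of $V$. The change of variables $\mathrm{id}+\partial_\theta^{-1}\tilde V$ removes $\tilde V$, up to a term smaller by the factor $\varepsilon^2L^2$. After two such changes the field is $\bar V+O(\varepsilon^6L^6)$. By (7.1), both changes obey (7.4).

Let $\bar\Phi$ be the flow of $\bar V$. Its $s$-component solves an equation independent of $\theta$ and has bounded derivatives. Its $\theta$-component is found by integration. So the spatial derivatives of $\bar\Phi^{\pm1}$ are at most $CL$.

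The flow of $\bar V+O(\varepsilon^6L^6)$ is therefore $\bar\Phi\circ\Psi$, where $\Psi$ is the flow of a field of size $\varepsilon^6L^C$. Thus $\Psi=\mathrm{id}+O(\varepsilon^4L^C)$. The final change of variables $\bar\Phi\circ\Psi\circ\bar\Phi^{-1}$ differs from the identity by $O(\varepsilon^4L^C)$, together with its first time derivative. This proves the claim.

*Step 3: verification of (A1)–(A3).* For a diffeomorphism $\Phi$, let $U_\Phi q=(\det\nabla\Phi)^{1/2}q\circ\Phi$. This operator is unitary. The operator $U=U_{\bar\Phi}U_\Xi$ conjugates $\mathcal D$ to $\partial_{\hat t}$. We apply Proposition 6.1 to $A=U\mathcal AU^{-1}$.

Since $U_{\bar\Phi}$ commutes with rotations, (A1) and (A2) may be checked for

$$\mathcal A^\sharp=U_\Xi\mathcal AU_\Xi^{-1}=mG^\sharp m-a^\sharp .$$

Here $G^\sharp$ is the form $G$ in the parametrization $x\circ\Xi$, and

$$m=\Big(\frac{b\circ\Xi}{\det\nabla\Xi}\Big)^{1/2}=\lambda^{-1/2}\big(1+\tfrac12\varepsilon\kappa+O_*\big),\qquad a^\sharp=a\circ\Xi=\tfrac12\varepsilon\kappa+O(\varepsilon^2L^{3/2}).$$

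These two expansions refer to spatial derivatives only.

Extend $\Xi$ into $\Omega_*$ as $(s,\theta)\mapsto(s,\theta)+\chi_\varepsilon\xi$. Its differential differs from the identity by at most $C(\|\xi^\theta\|_{C^1}+\varepsilon^{-1}\|\xi^s\|_{C^1})$. By (7.1) and (7.4), the coefficient matrices of $G^\sharp$ and $G^\circ$ differ by at most $C\varepsilon^2L^2$, as do their first $(s,\theta)$-derivatives. The differentiation principle gives

$$G^\sharp-G^\circ,\ \ [\partial_\theta,G^\sharp-G^\circ]=O_{\mathfrak h}(\varepsilon^2L^2),\qquad\partial_{\hat t}G^\sharp=O_{\mathfrak h}(\varepsilon^2L).\tag{7.5}$$

With (4.3) and (4.4), this yields $\mathcal A^\sharp=\lambda^{-1}G^\circ+O_{\mathfrak h}(\varepsilon L)$. So (A1) follows from (4.2).

Let $\bar G$ be the rotational average of $G^\circ$. Lemma 4.2 gives $G^\circ=\bar G+O_{\mathfrak h}(\varepsilon L^{1/2})$. Expand

$$[\partial_\theta,\mathcal A^\sharp]=m[\partial_\theta,G^\sharp]m+m_\theta G^\sharp m+mG^\sharp m_\theta-a^\sharp_\theta .$$

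Use (4.4) for the multipliers, and the mean-zero case of (4.3) for $a^\sharp_\theta$. We obtain

$$[\partial_\theta,\mathcal A^\sharp]=\frac{Q_1+Q_{-1}}\lambda+\frac\varepsilon{2\lambda}(\kappa_\theta\bar G+\bar G\kappa_\theta)-\frac\varepsilon2\kappa_\theta+O_{\mathfrak h}(\varepsilon^2L^2).$$

The explicit terms have frequencies $\pm1$ and are $O_{\mathfrak h}(\varepsilon L^{1/2})$. This is (A2).

For (A3), put $X=\bar V^s\partial_s+\omega\partial_\theta$. We must show that

$$\partial_{\hat t}\mathcal A^\sharp+[X+\tfrac12\partial_s\bar V^s,\mathcal A^\sharp]=O_{\mathfrak h}(\varepsilon^2L).$$

Each of $\partial_s\bar V^s$ and $(\partial_{\hat t}+X)m$ is a $\theta$-independent function of size $O(\varepsilon^2L)$, plus $O(\varepsilon^{5/2})$. Also $(\partial_{\hat t}+X)a^\sharp=O(\varepsilon^{5/2})$. In view of (4.3), (4.4) and (7.5), only the Lie derivative of $G^\sharp$ along $X$ remains.

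Extend $X$ as $\chi\bar V^s\partial_s+\tilde\chi\omega\partial_\theta$. Here $\tilde\chi$ is a logarithmic cutoff with $\tilde\chi(\varepsilon)=1$, supported in $r<\varepsilon^{1/2}$, and satisfying $|r\tilde\chi'|\le C/L$. By (4.1), the Lie derivative of the coefficient matrix is bounded by

$$C\varepsilon^2+C\|\omega\|_{C^1}(L^{-1}+\varepsilon^{1/2})\le C\varepsilon^2L .$$

This proves (A3).

*Step 4: higher derivatives.* Transport the norm $\mathcal N$ of Proposition 6.1 back by $U$. It is uniformly equivalent to $\|G^{1/4}q\|+\|G^{-1/4}p\|$. It is also equivalent to the norm of $H^{1/4}\times H^{-1/4}$, up to powers of $\varepsilon$.

Apply $\partial^\alpha=\partial_{s,\theta}^\alpha$, $|\alpha|=k$, to (7.3). The terms of order $k$ in $[\partial^\alpha,\mathcal D]$ have coefficients $\nabla V=O_*$. Multiplication by these has norm at most $C\varepsilon^2L^2$ on $L^2$ and on $\mathfrak h$. By interpolation and duality, the same bound holds for $\mathcal N$.

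Gronwall's inequality for $\sum_{|\alpha|=k}\mathcal N(\partial^\alpha q,\partial^\alpha p)$ therefore produces the factor

$$\exp\Big(C_k\varepsilon^2L^2\cdot\frac{2T}{\varepsilon^2L}\Big)=\varepsilon^{-2C_kT}.$$

All other commutators are of lower order. An $i$-fold commutator of $\mathcal A$ with derivatives maps $H^{1/2}$ to $H^{-1/2}$ with norm at most $M_i(1+\|h\|_{i+d_1})$, for a fixed $d_1$. Commuting once more and interpolating gives a bound of the same form from $H^{3/4}$ to $H^{-1/4}$.

Put $E_l=\sup_\tau(\|q\|_{H^{l+1/4}}+\|p\|_{H^{l-1/4}})$. We have shown that

$$E_k\le M_k\Big(\|g_1\|_{k+1}+\|\beta g_1\|_k+\sum_{i=1}^k(1+\|h\|_{i+d_1})E_{k-i+1/2}\Big).$$

In particular, $E_0\le M_0\|g\|_1$. Take $d>d_1$, so that $\|h\|_{d_1+1}$ is bounded. With $\vartheta=(i-\frac12)/k$, interpolation bounds the $i$-th summand by

$$CE_k^{1-\vartheta}\big((1+\|h\|_{k+d_1+1})E_0\big)^\vartheta .$$

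Young's inequality absorbs $E_k$, at the cost of a further power of $\varepsilon$.

Finally, (7.3) trades each $\tau$-derivative for one spatial derivative, again at polynomial cost. Since $\dot h=j^{-1}b^{-1/2}(p-\beta q)$, the usual product and interpolation inequalities give (ii) for a sufficiently large fixed $d$. ∎

## 8. Proof of the theorems

**Proposition 8.1.** *For every $k$ there is $N$ such that the following holds for small $\varepsilon$. If $h_*$ is smooth and $\|h_*-h_a\|_N\le\varepsilon^N$, then there is a smooth solution of $F(h)=0$ with the same initial values $(h,h_\tau)$ as $h_*$, and $\|h-h_*\|_k\le\varepsilon^k$.*

*Proof.* We follow Saint Raymond's version of the Nash–Moser scheme [18], keeping track of $\varepsilon$. We may assume $k\ge d\ge4$.

To preserve initial data, put

$$\tilde S_Ry=S_Ry-(S_Ry)|_{\tau=0}-\tau(\partial_\tau S_Ry)|_{\tau=0}.$$

On functions with $y=y_\tau=0$ at $\tau=0$, this operator obeys the smoothing estimates with one extra factor $R$.

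Set $\nu=8d+8$, $l=20(k+d+\nu)+d$ and $R_{n+1}=R_n^{5/4}$. Take $R_0$ to be so large a power of $1/\varepsilon$ that it exceeds $\varepsilon^{-k-1}$ and all the finitely many constants $M_i$, $i\le l$, used below. Starting from $h_0=h_*$, define

$$h_{n+1}=h_n+\tilde S_{R_n}y_n,\qquad F'(h_n)y_n=-F(h_n),$$

using Proposition 7.1(ii). For $i\ge2d$, that proposition gives

$$\|y_n\|_{i-2d}\le M_i(1+\|h_n\|_i),\qquad1+\|h_{n+1}\|_i\le M_iR_n^{2d+1}(1+\|h_n\|_i).\tag{8.1}$$

We prove by induction that

$$\|h_n-h_*\|_k\le\sum_{i<n}R_i^{-8\nu},\qquad1+\|h_n\|_l\le R_n^\nu,\qquad\|F(h_n)\|_0\le R_n^{-10\nu}.\tag{8.2}$$

For $n=0$ this follows from Propositions 5.2 and 7.1(i), if $N$ is large. The first inequality keeps the iterates in the range of Proposition 7.1. The second propagates by (8.1), because $2d+2+\nu=5\nu/4$.

Interpolating between the third inequality and $\|F(h_n)\|_{l-d}\le R_n^{\nu+1}$ gives $\|F(h_n)\|_{k+d}\le R_n^{-9\nu}$. Hence

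$$\|y_n\|_k\le2R_n^{1-9\nu},\qquad\|\tilde S_{R_n}y_n\|_k\le R_n^{-8\nu}.$$

This propagates the first inequality. By Taylor's formula and (8.1),

$$
\begin{aligned}
\|F(h_{n+1})\|_0&\le M_0\big(\|y_n-\tilde S_{R_n}y_n\|_d+\|\tilde S_{R_n}y_n\|_d^2\big)\\
&\le CR_n^{\nu+3d+3-l}+R_n^{1-16\nu}\le R_{n+1}^{-10\nu}.
\end{aligned}
$$

This proves (8.2).

Now fix $\varepsilon$ and any $i\ge2d$. Since $M_i\le R_n$ for large $n$, (8.1) gives $\|h_n\|_i\le C(\varepsilon,i)R_n^\nu$. Interpolation with $\|h_{n+1}-h_n\|_0\le R_n^{-8\nu}$ shows convergence in $C^{\lfloor i/2\rfloor}$. The limit is therefore smooth and has all the stated properties. ∎

**Proof of Theorem 1.** Apply Proposition 8.1 with $h_*=h_a$, letting $k$ tend to infinity sufficiently slowly as $\varepsilon\to0$. This gives smooth solutions of $F(h^\varepsilon)=0$ with $h^\varepsilon-h_a=O(\varepsilon^N)$ for every $N$. By the reduction in Section 5 and elliptic regularity, they define smooth solutions of (1.1).

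Part (a) follows from Lemma 3.1 and interpolation. Parts (b) and (c) follow from Proposition 5.2 and (3.1).

For (d), recall that the leading term in (5.1) has mean zero. By (4.2),

$$\|u-u_\gamma\|_{L^2(\Omega)}=\|G\psi\|_{\mathfrak h^*}\le C(\varepsilon+\varepsilon^2L^{3/2}).$$

Finally, $\operatorname{curl}(1_\Omega u)$ is the measure $n\times u\,dS$ on $\Sigma$. Its density with respect to $ds\,d\theta$ is

$$Jn\times u=\big(\lambda\varepsilon e_r+O(\varepsilon^2)\big)\times\big(\varepsilon^{-1}e_\theta+O(L)\big)=\gamma_s+O(\varepsilon L).$$

Together with (a), this proves (d). ∎

**Proof of Theorem 2.** Let $(y_0,y_1)$ be the difference between the given initial data and those of $h^\varepsilon$. Apply Proposition 8.1 to $h_*=h^\varepsilon+y_0+\tau y_1$, with $k+1$ in place of $k$, and enlarge $N$. ∎
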